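\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\aeff}{\mathrm{a}^{\rm eff}}
\newcommand{\Aeff}{\mathcal{A}^{\rm eff}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\title[Asymptotic decomposition to all orders]{Asymptotic decomposition to all orders for parabolic equations in a random medium}
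\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for a divergence form parabolic operator in dimension $d\ge2$ whose coefficients are random in space, oscillate on the scale $\eps$ and have a finite range of dependence. The ellipticity contrast is arbitrary. In such a medium only finitely many stationary correctors exist, and the classical expansions stop at a finite order.

We prove that the law of the solution nevertheless has a complete asymptotic expansion. All joint cumulants of spatial averages of local polynomial functions of the solution and its gradient expand to all orders in $\eps$ and $\log\eps$. Each term depends on the medium through finitely many constants. We deduce an Edgeworth expansion of arbitrary order, and a decomposition in law whose random terms are polynomials of the Gaussian limit. The same results hold for the elliptic problem.
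\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s_intro}

This paper concerns the behaviour, to every order in the small parameter $\eps$, of the solution of the Cauchy problem
\begin{equation}\label{eq:cauchy}
\left\{\begin{array}{l}
\displaystyle \partial_t u^\eps=\dv\Big[a\Big(\frac x\eps\Big)\nabla u^\eps\Big]=\cA^\eps u^\eps\qquad\hbox{in }\R^d\times(0,\infty),\\[3mm]
u^\eps(x,0)=\imath(x).
\end{array}\right.
\end{equation}
The dimension is $d\ge2$, and $a$ is a uniformly elliptic stationary random matrix field with a finite range of dependence. It need not be symmetric, continuous, or close to a constant.

By \cite{Ko,PV}, the function $u^\eps$ converges to the solution of a deterministic problem with constant coefficients,
\begin{equation}\label{eq:hom}
\partial_tu^0=\dv(\aeff\nabla u^0)=\Aeff u^0,\qquad u^0(x,0)=\imath(x).
\end{equation}

In periodic homogenization the limit is the first term of a complete asymptotic series, see \cite{BP}. For coefficients that are periodic in space and random in time, Kleptsyna, Piatnitski and Popier \cite{KPP1,KPP2,KPP3} obtained a decomposition of $u^\eps$ that ends with a Gaussian term, the solution of an SPDE. Their work leads to two questions. Can such a decomposition be continued past the Gaussian term? Does it survive when the microstructure is random in space, so that cell problems on a torus are no longer available?

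For media that are random in space, rates of convergence go back to \cite{Yu}, and optimal rates were proved in \cite{GO11,GO,AKM}. The higher order theory, developed mostly for elliptic equations, has three branches. Each of them stops at a finite order.
\begin{itemize}
\item In general, stationary square integrable correctors exist only below the order $d/2$. The accuracy of two-scale expansions saturates at $\eps^{d/2}$, see \cite{Gu,BFFO,DO}.
\item At the order $\eps^{d/2}$ Gaussian fluctuations appear \cite{GM,DGO}. For Gaussian coefficient fields, Duerinckx and Otto \cite{DO} described them up to the relative order $d/2$.
\item For small ellipticity contrast, the mean of the solution has been expanded up to an order close to $2d$, see \cite{Bo,KL,KeL,DLP}. For Gaussian fields of arbitrary contrast, Duerinckx \cite{Du} reached every order below $d$.
\end{itemize}

Our main result, Theorem \ref{thm:main}, answers both questions for problem \eqref{eq:cauchy} and has no limitation on the order. We describe it for the simplest quantity, $Y^\eps=\int\varphi(x)u^\eps(x,t)\,dx$. For every $r\ge1$ the cumulant of order $r$ has a complete expansion
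\[
\kappa_r(Y^\eps)\sim\eps^{d(r-1)}\sum_{j\ge0}\ \sum_{0\le l\le j/d}c_{j,l}\,\eps^j\log^l\eps .
\]
The medium enters $c_{j,l}$ through finitely many numbers, which play the role of higher order effective coefficients. The law of $\eps^{-d/2}(Y^\eps-\mE Y^\eps)$ has a complete expansion around a Gaussian law. If the Gaussian limit $X^0$ is not degenerate, then in law, and to all orders,
\[
Y^\eps\sim\sum_{j,l}\eps^j\log^l\eps\;y_{j,l}+\eps^{d/2}\Big(X^0+\sum_{j\ge1,\,l}\eps^{j/2}\log^l\eps\;V_{j,l}(X^0)\Big),
\]
with deterministic numbers $y_{j,l}$ and polynomials $V_{j,l}$. The theorem also covers fluxes, energies and other local polynomial functions of $(u^\eps,\nabla u^\eps)$. It therefore describes the statistics of the microscopic oscillations as well.

This may look incompatible with the absence of higher order correctors, so we explain how the proof avoids them. We introduce an intermediate length $\mu=R\eps$, where $R\approx\eps^{-\eta}$ and $\eta>0$ is very small. The scales below $\mu$ are treated exactly, by an auxiliary problem with an absorption term that acts on low frequencies only. Above the scale $\mu$, what remains of the medium is a smooth and almost local perturbation of $\aeff$ of size at most $R^{-1/4}$. Finitely many steps of perturbation theory then give any prescribed accuracy. For fixed $R$, the cumulants of this approximation are finite sums of momentum integrals, which we expand in $\mu$ and $\log\mu$. The coefficients depend on $R$. However, one value of $R$ serves a whole interval of values of $\eps$, and $Y^\eps$ does not depend on $R$. This forces the coefficients to converge as $R\to\infty$.

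Several ideas come from elsewhere. Alternating between a heterogeneous problem with absorption and the homogenized problem is the principle of the iterative method of \cite{AHKM}. The operator $T$ below is the $T$-matrix of multiple scattering theory. Expansions of Feynman integrals in powers and logarithms are classical \cite{We,BCM}; we prove the version that we need. The form of our result is the one predicted by Symanzik \cite{Sy} for cutoff effects in lattice field theories. The passage from cumulants to laws follows the method of \cite{Ja,SS}.

\subsection{Organization of the paper}

Section \ref{s_setup} contains the assumptions, the main results and the auxiliary problems. In Section \ref{s_exp} we approximate $u^\eps$ to any order (Proposition \ref{prop:approx}). Section \ref{s_int} is deterministic and gives the expansion of momentum integrals (Proposition \ref{prop:int}). In Section \ref{s_cum} we expand the cumulants and remove the parameter $R$. Section \ref{s_law} deals with the law, and Section \ref{s_ell} with the elliptic problem.

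\section{Problem setup and main result}\label{s_setup}

We write $B(y,\ell)$ for balls, $\langle x\rangle=(1+|x|^2)^{1/2}$ and $Dv=(v,\nabla v)$. The Schwartz space is denoted by $\cS$, and $\kappa(\cdot,\dots,\cdot)$ is the joint cumulant. Thus $\kappa(Y)=\mE Y$, and $\kappa(Y_1,Y_2)$ is the covariance.

\subsection{Assumptions}
Condition {\bf (A)} consists of the following four hypotheses.
\begin{enumerate}
\item[(a1)] For some $\nu\in(0,1)$, the realizations of $a$ belong to the set $\mathfrak A$ of measurable real matrix fields such that
\[
\nu|\zeta|^2\le\zeta\cdot a(y)\zeta,\qquad|a(y)\zeta|^2\le\zeta\cdot a(y)\zeta,\qquad y,\zeta\in\R^d .
\]
\item[(a2)] The law of $a$ is invariant under the translations of $\R^d$.
\item[(a3)] The restrictions of $a$ to two open sets at distance greater than $1$ are independent.
\item[(a4)] The initial condition $\imath$ is real and belongs to $\cS(\R^d)$.
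\end{enumerate}
Any bounded uniformly elliptic field satisfies (a1) after multiplication by a constant.

We use only one result of quantitative homogenization, namely \cite[Corollary 2]{GO}; for symmetric coefficients see also \cite[Chapters 4 and 6]{AKM}. Under (a1)--(a3) the matrix $\aeff$ satisfies the bounds in (a1), and there are random functions $\chi_j$ and skew-symmetric matrix fields $\sigma_j$ in $H^1_{\rm loc}(\R^d)$ such that
\begin{gather}
a(e_j+\nabla\chi_j)=\aeff e_j+\dv\sigma_j,\qquad j=1,\dots,d,\label{eq:cor}\\
\big\|\,\|(\chi_j,\sigma_j)\|_{L^2(B(y,1))}\big\|_{L^m(\Omega)}\le C_m\log^{1/2}(2+|y|),\qquad m<\infty.\label{eq:growth}
\end{gather}

\subsection{Main result}

A \emph{local density of degree} $p\ge1$ is a map that assigns a real function $F_a[w_1,\dots,w_p]\in L^1_{\rm loc}(\R^d)$ to $a\in\mathfrak A$ and $w_1,\dots,w_p\in L^2_{\rm loc}(\R^d;\R^{1+d})$. We require that it be measurable in $a$, linear in each $w_s$, and commute with simultaneous translations of $a,w_1,\dots,w_p$. Its restriction to $B(0,1)$ must depend on $a$ only through $a|_{B(0,2)}$, and
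\begin{equation}\label{eq:density}
\|F_a[w_1,\dots,w_p]\|_{L^1(B(0,1))}\le C\prod_{s=1}^p\|w_s\|_{L^2(B(0,2))} .
\end{equation}
We extend $F_a$ multilinearly to complex arguments and put
\[
\cY(\varphi;h_1,\dots,h_p)=\int_{\R^d}\varphi(x)\,F_a[h_1(\eps\,\cdot),\dots,h_p(\eps\,\cdot)]\Big(\frac x\eps\Big)dx .
\]
An \emph{observable} is a random variable
\begin{equation}\label{eq:obs}
Y^\eps=\cY\big(\varphi;Du^\eps(\cdot,t),\dots,Du^\eps(\cdot,t)\big),
\end{equation}
where $t>0$ and $\varphi\in\cS(\R^d)$ is real. Examples are the integrals against $\varphi$ of $u^\eps$, of $(u^\eps)^2$, of a component of the flux $a(\cdot/\eps)\nabla u^\eps$, and of the energy density $\nabla u^\eps\cdot a(\cdot/\eps)\nabla u^\eps$. One may also take any product of averages of $Du^\eps$ over $B(x,\eps)$, multiplied by a bounded function of the medium in this ball.

For a series of powers of $\eps$ multiplied by logarithms, the symbol $\sim$ has the usual meaning: for every $N$, the terms with exponent at most $N$ approximate the left-hand side up to $o(\eps^N)$.

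\begin{theorem}\label{thm:main}
Assume Condition {\bf (A)}. Let $Y_1^\eps,\dots,Y_r^\eps$, $r\ge1$, be observables with test functions $\varphi_i$, times $t_i$ and densities of degrees $p_i$.
\begin{enumerate}
\item[(i)] There are numbers $c_{j,l}$ such that
\begin{equation}\label{eq:main1}
\kappa(Y_1^\eps,\dots,Y_r^\eps)\sim\eps^{d(r-1)}\sum_{j\ge0}\ \sum_{0\le l\le j/d}c_{j,l}\,\eps^j\log^l\eps .
\end{equation}
\item[(ii)] Each coefficient is a finite sum
\[
c_{j,l}=\sum_{i}\beta_i\;\cU_i(\imath,\varphi_1,\dots,\varphi_r,t_1,\dots,t_r).
\]
The functionals $\cU_i$ are determined by $d,\nu,\aeff,j$ and $p_1,\dots,p_r$. The constants $\beta_i$ depend on the law of $a$ and on the densities, but not on the initial condition, the test functions or the times.
\item[(iii)] Let $X^\eps=\eps^{-d/2}(Y_i^\eps-\mE Y_i^\eps)_{i\le r}$. There are a centred Gaussian vector $X^0$ and polynomials $P_{j,l}$, vanishing at the origin, such that for all $\Psi\in\cS(\R^r)$
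\begin{equation}\label{eq:main2}
\mE\Psi(X^\eps)\sim\mE\Psi(X^0)+\sum_{j\ge1}\ \sum_{0\le l\le j/(2d)}\eps^{j/2}\log^l\eps\;\mE\big[P_{j,l}(\nabla)\Psi(X^0)\big].
\end{equation}
\item[(iv)] If the covariance of $X^0$ is invertible, there are polynomial maps $V_{j,l}:\R^r\to\R^r$ such that for every $N$ and $\Psi\in\cS(\R^r)$
\[
\mE\Psi(X^\eps)=\mE\Psi\Big(X^0+\sum_{j=1}^{2N}\ \sum_{0\le l\le j/(2d)}\eps^{j/2}\log^l\eps\;V_{j,l}(X^0)\Big)+o(\eps^N).
\]
\end{enumerate}
\end{theorem}

The elliptic counterpart reads as follows.

\begin{theorem}\label{thm:ell}
Assume {\rm(a1)--(a3)}. Let $f\in\cS(\R^d;\R^d)$, and let $\nabla u^\eps\in L^2(\R^d)$ solve $-\cA^\eps u^\eps=\dv f$. Then statements {\rm(i)--(iv)} hold for all observables whose densities involve only $\nabla u^\eps$, with $f$ in place of $\imath$ and without the times $t_i$.
\end{theorem}

\begin{remark}[Powers and logarithms]
No logarithm occurs below the relative order $d$. For $d=3$, the proof shows that the successive corrections in \eqref{eq:main2} are multiples of $\eps$, $\eps^{3/2}$, $\eps^2$, $\eps^{5/2}$, $\eps^3\log\eps$, $\eps^3$, and so on. We do not claim that every admissible term is present.
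\end{remark}

\begin{remark}[Effective parameters]
The terms of \eqref{eq:main2} up to a given order are computed from finitely many terms of \eqref{eq:main1}. Fix the densities and an order $N$. By (ii), two media with the same $\aeff$ and the same values of finitely many further constants give the same expansions up to $o(\eps^N)$, for all initial conditions and all test functions.
\end{remark}

\begin{remark}[Scope]
Statements (iii) and (iv) concern smooth functions $\Psi$; no coupling is asserted. The functionals $\cU_i$ are allowed to be nonlocal. We do not study the order up to which the mean obeys a local equation, which is the subject of \cite{Bo,KL,DLP,Du}. The time dependent coefficients of \cite{KPP1,KPP2,KPP3} are not treated here.
\end{remark}

\subsection{Auxiliary problems}\label{ss_aux}

Here the unit of length is the intermediate scale. For $R\ge1$ we set
\[
a_R=a(R\,\cdot),\qquad b=a_R-\aeff,\qquad\cA_R=\dv(a_R\nabla\,\cdot),\qquad q(k)=k\cdot\aeff k .
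\]
Let $J=e^{\Delta}$. The same letter denotes the Gaussian kernel of this operator, and $J_y=J(\cdot-y)$. Fix $c_0>0$ such that
\begin{equation}\label{eq:coer}
e^{-3|k|^2}+\nu|k|^2\ge2c_0(1+|k|^2),\qquad k\in\R^d .
\end{equation}
For $\lambda\in\mathbb C$ with $|\lambda|\le c_0$ and a vector field $g\in L^2$, the equation
\begin{equation}\label{eq:aux}
(\lambda+J^3-\cA_R)w=\dv(bg)
\end{equation}
is coercive on $H^1(\R^d)$. Its solution $w[g]$ is analytic in $\lambda$. For a parameter $\mu\in(0,1)$, a function $h_0$ and a vector field $h$, we define
\[
Tg=b\,(g+\nabla w[g]),\qquad M_\lambda(h_0,h)=\big(h_0+\mu w[h],\ h+\nabla w[h]\big).
\]
Let $W(y_0,y_1)$ be the kernel of the operator $W=JTJ$, so that
\[
W_{ij}(y_0,y_1)=\int J_{y_0}\,e_i\cdot T(J_{y_1}e_j)\,dx .
\]
With a density $F$ of degree $p$ and parameters $\lambda_1,\dots,\lambda_p$ we associate the kernel
\[
U_{i_1\dots i_p}(y_0,\dots,y_p)=\int J_{y_0}(x)\,F_a[g_1(\cdot/R),\dots,g_p(\cdot/R)](Rx)\,dx,
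\]
where $g_s=M_{\lambda_s}(J_{y_s}e_{i_s})$ and $e_{i_s}$ runs over the basis of $\R^{1+d}$. It is a polynomial in $\mu$.

Consider a function $K[a](y)$ of $a\in\mathfrak A$ and $y=(y_0,\dots,y_s)$, depending on $R$ and analytically on parameters $|\lambda_i|<c_0$. We call it a \emph{local kernel} with base point $y_0$ if it is smooth in $y$, commutes with simultaneous translations of $a_R$ and $y$, and satisfies, for every multi-index $\gamma$,
\begin{align}
|\partial^\gamma K[a](y)|&\le C_\gamma e^{-c\diam y},\label{eq:K1}\\
|\partial^\gamma K[a](y)-\partial^\gamma K[a'](y)|&\le C_\gamma e^{-c\ell}\quad\hbox{if }a_R=a_R'\hbox{ on }B(y_0,\ell).\label{eq:K2}
\end{align}
Here $\diam y$ is the diameter of $\{y_0,\dots,y_s\}$, and the constants must be independent of $R$, $\lambda_i$, $a$ and $a'$.

\begin{lemma}\label{lem:local}
The kernel $W$ and the coefficients of the polynomial $\mu\mapsto R^{-dp/2}U$ are local kernels.
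\end{lemma}

\begin{proof}
Let $\rho$ be a bounded function with $|\nabla\rho|\le c_1$. The kernel of $J^3$ is Gaussian, so Schur's test gives $\|e^\rho J^3e^{-\rho}-J^3\|_{L^2\to L^2}\le Cc_1$ for $c_1\le1$. Suppose that $(\lambda+J^3-\cA_R)w=\dv g$. Testing with $e^{2\rho}\overline w$ and using \eqref{eq:coer}, we obtain for $c_1$ small enough
\[
\|e^\rho Dw\|_{L^2}\le C\|e^\rho g\|_{L^2}.
\]
By monotone convergence this holds for $\rho=c_1|\cdot-y|$. Consequently,
\begin{equation}\label{eq:weighted}
\big\|e^{c_1|\cdot-y|}Dw[g]\big\|_{L^2}\le C_\gamma\qquad\hbox{for }g=\partial^\gamma J_y\,e_i .
\end{equation}
Derivatives of $W$ and $U$ fall on the Gaussians $J_{y_s}$. Hence \eqref{eq:weighted} gives \eqref{eq:K1} for $W$. By \eqref{eq:density} and a change of variables,
\begin{equation}\label{eq:Ubound}
|U|\le CR^{dp/2}\int\sup_{B(x,1)}|J_{y_0}|\ \prod_{s=1}^p\|g_s\|_{L^2(B(x,2))}\,dx,
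\end{equation}
and likewise for the derivatives. This gives \eqref{eq:K1} for the coefficients of $R^{-dp/2}U$.

To prove \eqref{eq:K2} we may assume $\diam y\le\ell/2$, since otherwise \eqref{eq:K1} applies. Then $a_R=a'_R$ on each ball $B(y_s,\ell/2)$. If $w'[g]$ corresponds to $a'$, we have
\[
(\lambda+J^3-\cA_R)(w[g]-w'[g])=\dv\big((a_R-a_R')(g+\nabla w'[g])\big).
\]
For $g=\partial^\gamma J_{y_s}e_i$, estimate \eqref{eq:weighted} shows that $\|w[g]-w'[g]\|_{H^1}\le C_\gamma e^{-c_1\ell/2}$. The remaining dependence on $a$ is through $b$ and $F_a$. These are unchanged on $B(y_0,\ell-3)$, and outside this ball $J_{y_0}$ and its derivatives are exponentially small. This proves \eqref{eq:K2}.
\end{proof}

The \emph{truncation at range} $\ell$ of $\partial^\gamma K(y)$ is obtained by replacing $a_R$ with the identity matrix outside $B(y_0,\ell)$.

\begin{lemma}\label{lem:cum}
Let $K_1,\dots,K_m$ be local kernels. The function
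\[
\kappa\big(K_1(y^1),\dots,K_m(y^m)\big)
\]
is invariant under a common translation of all the points. It is a Schwartz function of their differences, with seminorms bounded uniformly in $R$ and $\lambda_i$.
\end{lemma}

\begin{proof}
The invariance follows from (a2). Derivatives of local kernels are local kernels, so it suffices to bound the cumulant by $Ce^{-c\delta}$, where $\delta$ is the diameter of the set of all points. If some $\diam y^i\ge\delta/4$, we use \eqref{eq:K1}. Otherwise the base points split into two nonempty groups at distance at least $\delta/(2m)$. We truncate all kernels at range $\delta/(6m)$, which costs $Ce^{-c\delta}$ by \eqref{eq:K2}. If $\delta>6m$, the two groups of truncated kernels are independent by (a3), and their joint cumulant vanishes.
\end{proof}

The next lemma is the only place where \eqref{eq:cor} and \eqref{eq:growth} are used.

\begin{lemma}\label{lem:small}
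For every $m<\infty$,
\[
\|W(y_0,y_1)\|_{L^m(\Omega)}\le C_mR^{-1/4}e^{-c|y_0-y_1|}.
\]
\end{lemma}

\begin{proof}
By stationarity we take $y_1=0$. Let $g=J_0e_i$, $\chi_j^R=R^{-1}\chi_j(R\,\cdot)$ and $\sigma_j^R=R^{-1}\sigma_j(R\,\cdot)$. By \eqref{eq:growth},
\[
\big\|\,\|(\chi_j^R,\sigma_j^R)\|_{L^2(B(x,1))}\big\|_{L^m(\Omega)}\le C_mR^{-1/2}\langle x\rangle .
\]
Put $\tilde w=w[g]-\chi_j^Rg_j$, with summation over $j$. From \eqref{eq:cor} and the skew symmetry of $\sigma_j$ we get
\[
(\lambda+J^3-\cA_R)\tilde w=\dv\big((a_R\chi_j^R-\sigma_j^R)\nabla g_j\big)-(\lambda+J^3)(\chi_j^Rg_j).
\]
Hence $\|\nabla\tilde w\|_{L^2}$ is $O(R^{-1/2})$ in $L^m(\Omega)$. Again by \eqref{eq:cor},
\[
Tg=b\,(\nabla\tilde w+\chi_j^R\nabla g_j)+(\dv\sigma_j^R-\aeff\nabla\chi_j^R)\,g_j .
\]
We integrate against $J_{y_0}$, by parts in the last term, and find that $W(y_0,0)$ is $O(R^{-1/2})$ in $L^m(\Omega)$, uniformly in $y_0$. The geometric mean of this bound and \eqref{eq:K1} is the claim.
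\end{proof}

\section{Expansion of the solution}\label{s_exp}

We return to the macroscopic variable and set
\[
\mu=R\eps .
\]
This parameter will always be small. If $G$ is an operator of Section \ref{ss_aux}, then $G^\mu$ denotes its rescaled version, $(G^\mu h)(x)=G[h(\mu\,\cdot)](x/\mu)$. For a Fourier multiplier with symbol $G(k)$, the symbol of $G^\mu$ is $G(\mu\xi)$.

The numerical ranges of $-\cA^\eps$ and $-\Aeff$ lie in the sector $|\arg z|\le\arccos\nu$. Fix $\vartheta\in(\pi/2,\pi-\arccos\nu)$, and let $\Gamma$ be the boundary of $\{|z|\ge1,\ |\arg z|\le\vartheta\}$, oriented upwards. Then
\begin{equation}\label{eq:contour}
u^\eps(\cdot,t)=\frac1{2\pi\ii}\int_\Gamma e^{zt}(z-\cA^\eps)^{-1}\imath\;dz .
\end{equation}
For $z\in\Gamma$ we have $|z+q(\xi)|\ge c(|z|+|\xi|^2)$ and the energy estimate
\begin{equation}\label{eq:energy}
\|(z-\cA^\eps)^{-1}(h_0+\dv h)\|_{H^1}\le C(\|h_0\|_{L^2}+\|h\|_{L^2}).
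\end{equation}
Let $\Gamma_\mu=\{z\in\Gamma:\mu^2|z|\le c_0/2\}$. For $z\in\Gamma_\mu$ we use the auxiliary problems with $\lambda=\mu^2z$.

Fix an even function $\psi\in C_0^\infty(\R^d)$ equal to $1$ near the origin, and introduce the Schwartz symbols
\[
H(k)=\frac{e^{-|k|^2}}{\lambda+e^{-3|k|^2}+q(k)},\qquad H_0(k)=\psi(k)e^{|k|^2}.
\]
Note that $JH_0=\psi$. The role of the two-scale expansion is played by the operator
\[
\cE v=v+\mu\,w^\mu[\nabla v],\qquad D\cE v=M_\lambda^\mu Dv .
\]

\begin{lemma}\label{lem:identity}
For $v\in H^1(\R^d)$,
\[
(z-\cA^\eps)\,\cE J^\mu v=J^\mu\big[(z-\Aeff)v-\dv(H^\mu W^\mu\nabla v)\big].
\]
\end{lemma}

\begin{proof}
Write $\tilde v=J^\mu v$, $\omega=\mu w^\mu[\nabla\tilde v]$, $b^\eps=a(\cdot/\eps)-\aeff$ and $Q=\mu^{-2}(J^3)^\mu$. Equation \eqref{eq:aux} becomes $(z+Q-\cA^\eps)\omega=\dv(b^\eps\nabla\tilde v)$. It has two consequences:
\[
(z-\cA^\eps)(\tilde v+\omega)=(z-\Aeff)\tilde v-Q\omega,\qquad(z+Q-\Aeff)\omega=\dv(T^\mu\nabla\tilde v).
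\]
Since $Q(z+Q-\Aeff)^{-1}=(JHJ)^\mu$, the second relation gives $Q\omega=J^\mu\dv(H^\mu W^\mu\nabla v)$. We substitute this in the first one.
\end{proof}

We define $v_i=v_i(x;z)$ recursively by
\begin{equation}\label{eq:vi}
v_0=(z-\Aeff)^{-1}H_0^\mu\imath,\qquad v_{i+1}=(z-\Aeff)^{-1}\dv(H^\mu W^\mu\nabla v_i).
\end{equation}
For $n\ge1$ the approximation of the observable \eqref{eq:obs} is
\[
Y^{\eps,R}=\cY(\psi^\mu\varphi;h,\dots,h),\qquad h=\frac1{2\pi\ii}\int_{\Gamma_\mu}e^{zt}\sum_{i<n}D\cE J^\mu v_i\;dz .
\]

We record some pointwise bounds. The field $Dv_{i+1}$ is obtained from $W^\mu\nabla v_i$ by the multiplier with symbol
\begin{equation}\label{eq:prop}
S_z(\xi)H(\mu\xi),\qquad S_z(\xi)=\frac{(1,\ii\xi)\otimes\ii\xi}{z+q(\xi)} .
\end{equation}
Uniformly in $z\in\Gamma$ we have $|\partial^\gamma S_z(\xi)|\le C_\gamma|\xi|^{-|\gamma|}$. The part of \eqref{eq:prop} with $|\xi|\approx2^i$ therefore has a kernel bounded by $C2^{id}(1+2^i\mu)^{-d-1}(1+2^i|x|)^{-d-1}$. Summing over $i\in\mathbb Z$, we see that the kernel of \eqref{eq:prop} is bounded by $Ck_\mu$, where
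\[
k_\mu(x)=(\mu+|x|)^{-d}.
\]
Also $|Dv_0(x)|\le C\langle x\rangle^{-d}$, uniformly in $z$ and $\mu$. Finally, for $0<s'<s\le d$ and $\mu\le1/2$,
\begin{equation}\label{eq:conv}
k_\mu*\langle\cdot\rangle^{-s}\le C|\log\mu|\,\langle\cdot\rangle^{-s'},\qquad\big(\mu^{-d}e^{-c|\cdot|/\mu}\big)*\langle\cdot\rangle^{-s}\le C\langle\cdot\rangle^{-s}.
\end{equation}

\begin{proposition}\label{prop:approx}
Let $0<\eta\le1/2$ and $N_1\ge1$. There is $n$, depending only on $d,p,\eta,N_1$, such that for all $m<\infty$, all small $\eps$, and $\frac12\eps^{-\eta}\le R\le\eps^{-\eta}$,
\[
\|Y^\eps-Y^{\eps,R}\|_{L^m(\Omega)}\le C_m\eps^{N_1}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:identity} the sum telescopes:
\[
(z-\cA^\eps)\sum_{i<n}\cE J^\mu v_i=\psi^\mu\imath-\dv\big(J^\mu H^\mu W^\mu\nabla v_{n-1}\big).
\]
Lemma \ref{lem:small}, H\"older's inequality and \eqref{eq:conv} give by induction
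\[
\|W^\mu\nabla v_{n-1}(x)\|_{L^m(\Omega)}\le C_{m,n}R^{-n/4}|\log\mu|^n\langle x\rangle^{-3d/4}.
\]
The right-hand side is square integrable in $x$. Since $\mu\le\eps^{1/2}$, the functions $\imath-\psi^\mu\imath$ and $\varphi-\psi^\mu\varphi$ are smaller than every power of $\eps$ in $\cS$. The contribution of $\Gamma\setminus\Gamma_\mu$ to \eqref{eq:contour} is smaller than every power of $\eps$ in $H^1$. By \eqref{eq:energy} and Minkowski's inequality, for $m\ge2$,
\[
\big\|\,\|Du^\eps(\cdot,t)-h\|_{L^2}\big\|_{L^m(\Omega)}\le C_{m,n}\eps^{n\eta/5}.
\]
The norm $\|Du^\eps(\cdot,t)\|_{L^2}$ is bounded by a constant, and \eqref{eq:density} implies
\begin{equation}\label{eq:crude}
|\cY(\varphi;h_1,\dots,h_p)|\le C\eps^{-dp/2}\sup_x\big(\langle x\rangle^{d+1}|\varphi(x)|\big)\prod_s\|h_s\|_{L^2}.
\end{equation}
It suffices to take $n\eta/5\ge N_1+dp/2$.
\end{proof}

By the definition of $U$,
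\begin{multline}\label{eq:tree}
Y^{\eps,R}=\sum_{i_1,\dots,i_p<n}\int_{\Gamma_\mu^p}\prod_{s=1}^p\frac{e^{z_st}dz_s}{2\pi\ii}\\
\times\int(H_0^\mu\varphi)(x_0)\;\mu^{-dp}\,U\Big(\frac{x_0}\mu,\dots,\frac{x_p}\mu\Big)\cdot\bigotimes_{s=1}^pDv_{i_s}(x_s;z_s)\,dx_0\cdots dx_p .
\end{multline}
After substituting \eqref{eq:vi} and writing out the components, each term of the inner integral is described by a \emph{tree}.
\begin{itemize}
\item The vertices are one kernel $U$ and $i_1+\dots+i_p$ kernels $W$. A kernel $K$ with $s+1$ arguments, called its legs, enters as $\mu^{-ds}K(\cdot/\mu)$. These are the only random factors.
\item An internal edge joins two legs and carries the kernel of a component of the multiplier \eqref{eq:prop}.
\item Each of the remaining $p+1$ legs is external. It carries a function with Fourier transform $g(\xi)H_0(\mu\xi)$, where $g$ is $\widehat\varphi$ or a component of $(1,\ii\xi)\widehat\imath/(z_s+q)$.
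\end{itemize}
All these integrals converge absolutely, by \eqref{eq:K1} and \eqref{eq:conv}.

\section{Asymptotic behaviour of momentum integrals}\label{s_int}

For $i\ge0$ let $\cP_i$ be the space of functions $P(\xi)/q(\xi)^{i+1}$, where $P$ is a homogeneous polynomial of degree $i+2$. This space has finite dimension, its elements are homogeneous of degree $-i$, and differentiation maps $\cP_i$ into $\cP_{i+1}$.

We say that a bounded Borel function $s$ on $\R^d$ is \emph{admissible} if there are $s^{(i)}\in\cP_i$ such that, for every $M$,
\[
\|s\|_M=\sup|s|+\sum_{i<M}\sup_{|\xi|=1}|s^{(i)}|+\sup_{|\xi|\ge1}|\xi|^M\Big|s-\sum_{i<M}s^{(i)}\Big|<\infty .
\]
Expanding $(z+q)^{-1}$ in powers of $z/q$, we see that the components of $S_z$ are admissible, and
\begin{equation}\label{eq:Snorm}
\|S_z\|_M\le C_M|z|^M,\qquad z\in\Gamma .
\end{equation}
Translates of admissible functions are admissible, and
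\begin{equation}\label{eq:shift}
\|s(\cdot+\zeta)\|_M\le C_M\langle\zeta\rangle^M\|s\|_M .
\end{equation}
Indeed, the component of degree $-i$ of the translate is $\sum_{|\gamma|\le i}\zeta^\gamma\partial^\gamma s^{(i-|\gamma|)}/\gamma!$. For $|\xi|\ge2\langle\zeta\rangle$ the remainder is estimated by Taylor's formula. For $1\le|\xi|\le2\langle\zeta\rangle$ every term is bounded by $C\|s\|_M(\langle\zeta\rangle/|\xi|)^M$.

Fix integers $L,L'\ge0$ and a finite family of linear maps
\[
A_e:(\R^d)^L\to\R^d,\qquad A_e':(\R^d)^{L'}\to\R^d,
\]
each of which is a linear combination of the $\R^d$-components with scalar coefficients. For admissible functions $s_e$, a Borel function $g$ and a Schwartz function $\Phi$, we consider
\begin{equation}\label{eq:I}
I(\mu)=\mu^{dL}\iint g(\zeta)\prod_es_e(A_e\xi+A_e'\zeta)\;\Phi(\mu\xi,\mu\zeta)\,d\xi\,d\zeta .
\end{equation}
If $L=0$ or $L'=0$, the corresponding integration is absent.

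\begin{proposition}\label{prop:int}
For each integer $N\ge1$ there are an integer $M$, a continuous seminorm $|\cdot|$ on $\cS$ and a finite-dimensional space $\cD$ of tempered distributions with the following property. They depend only on $N$, $q$ and the maps $A_e,A_e'$. If $\int|g|\langle\zeta\rangle^Md\zeta<\infty$, then for $0<\mu\le1$
\begin{equation}\label{eq:Iexp}
I(\mu)=\sum_{0\le j<N}\ \sum_{0\le l\le j/d}\langle\delta_{j,l},\Phi\rangle\,\mu^j\log^l\mu+O(\mu^{N-1/2}),
\end{equation}
where $\delta_{j,l}\in\cD$ depends only on $g$ and $(s_e)$. The coefficients and the constant in the remainder are bounded by
\[
C\,|\Phi|\,\prod_e\|s_e\|_M\int|g|\langle\zeta\rangle^Md\zeta .
\]
\end{proposition}

\begin{proof}
The case $L=L'=0$ is trivial. We argue by induction on $L$, in two steps.

\smallskip
\emph{Step 1: the statement for $(L,0)$ implies the statement for $(L,L')$.}
By Taylor's formula,
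\[
\Phi(k,\mu\zeta)=\sum_{|\gamma|<N}\frac{(\mu\zeta)^\gamma}{\gamma!}\,\partial_2^\gamma\Phi(k,0)+O\big(\mu^N|\zeta|^N\langle k\rangle^{-dL-1}\big).
\]
The functions $s_e$ are bounded, so the remainder contributes $O(\mu^N)$ to $I$. In each of the other terms we fix $\zeta$ and apply the case $L'=0$ to $s_e(\cdot+A_e'\zeta)$ and $\partial_2^\gamma\Phi(\cdot,0)$. By \eqref{eq:shift}, the coefficients and the remainder grow at most like a fixed power of $\langle\zeta\rangle$. The coefficients are measurable in $\zeta$, since they are recovered from the integral by successive limits as $\mu\to0$. After increasing $M$, we can therefore integrate against $g(\zeta)\zeta^\gamma$. The resulting distributions stay in a fixed finite-dimensional space. Multiplication by $\mu^{|\gamma|}$ preserves the condition $l\le j/d$, and terms with $j\ge N$ go into the remainder.

\smallskip
\emph{Step 2: the statement for $(L-1,1)$ implies the statement for $(L,0)$.}
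A factor with $A_e=0$ is a constant, so we may assume that all $A_e$ are nonzero. For any given $e$ we can take $\zeta=A_e\xi$ as a new variable in place of one component of $\xi$. Then $I$ equals $\mu^d$ times an integral of the form \eqref{eq:I}, with parameters $(L-1,1)$ and with $g=s_e$. By the induction hypothesis there is thus $M_1$ with the following property:
\begin{itemize}
\item[$(*)$] if $|s_e|\le C\langle\xi\rangle^{-M_1}$ for at least one $e$, then \eqref{eq:Iexp} holds, and only terms with $l\le j/d-1$ occur.
\end{itemize}
Let $\theta$ be a smooth function equal to $0$ for $|\xi|\le1$ and to $1$ for $|\xi|\ge2$. We decompose
\[
s_e=\sum_{i<M_1}\theta s_e^{(i)}+\tilde s_e,\qquad|\tilde s_e|\le C\|s_e\|_{M_1}\langle\xi\rangle^{-M_1}.
\]
All the summands are admissible, with norms controlled by those of $s_e$. We expand the product over $e$. Every term that contains some $\tilde s_e$ is covered by $(*)$.

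By multilinearity, it remains to treat finitely many integrals, those with $s_e=\theta h_e$, where $h_e$ belongs to a fixed basis of $\cP_{i_e}$ and $i_e<M_1$. For such an integral put $i=\sum_ei_e$, and write
\[
I(\mu)=\int\prod_e(\theta h_e)(A_ek/\mu)\,\Phi(k)\,dk .
\]
By Euler's identity,
\[
\mu I'(\mu)=iI(\mu)-G(\mu),\qquad G=\sum_eI_e,
\]
where $I_e$ is obtained from $I$ by replacing $\theta h_e$ with $(\xi\cdot\nabla\theta)h_e$. This function has compact support, so $(*)$ applies to $G$. Solving the differential equation, we get
\[
I(\mu)=\mu^i\Big(I(1)+\int_\mu^1\tau^{-i-1}G(\tau)\,d\tau\Big).
\]
A term $\tau^j\log^l\tau$ of $G$ produces a multiple of $\mu^i$ and terms $\mu^j\log^{l'}\mu$ with $l'\le l+1\le j/d$. Consider the remainder of $G$, which is $O(\tau^{N-1/2})$. If $i\ge N$, it contributes $O(\mu^{N-1/2})$. If $i<N$, we write $\int_\mu^1=\int_0^1-\int_0^\mu$ and obtain a multiple of $\mu^i$ plus $O(\mu^{N-1/2})$.

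This proves \eqref{eq:Iexp}, with coefficients that are continuous linear functionals of $\Phi$. Only finitely many new functionals have appeared, and we add them to $\cD$.
\end{proof}

\section{Expansion of the cumulants}\label{s_cum}

In this section $Y_1^\eps,\dots,Y_r^\eps$ are the observables of Theorem \ref{thm:main}, and $P=p_1+\dots+p_r$. By the \emph{data} we mean $(\imath,\varphi_1,\dots,\varphi_r,t_1,\dots,t_r)$.

\subsection{Expansion for fixed $R$}

\begin{proposition}\label{prop:fixedR}
Fix $n$ and $N$. Uniformly in $R\ge1$ and small $\mu=R\eps$,
\begin{multline*}
\kappa(Y_1^{\eps,R},\dots,Y_r^{\eps,R})\\
=R^{dP/2}\mu^{d(r-1)}\Big[\sum_{0\le j<N}\ \sum_{0\le l\le j/d}c_{j,l}(R)\,\mu^j\log^l\mu+O(\mu^{N-1/2})\Big].
\end{multline*}
The coefficients $c_{j,l}(R)$ do not depend on $\eps$. As functions of the data, they belong to a finite-dimensional space $\mathbb U$ determined by $d,\nu,\aeff,n,N$ and $p_1,\dots,p_r$.
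\end{proposition}

\begin{proof}
We insert \eqref{eq:tree} in the cumulant and use multilinearity. Fix one tree for each observable, and fix $z=(z_1,\dots,z_P)\in\Gamma_\mu^P$. Let $v$ be the total number of vertices. The $r$ trees then have $v-r$ internal edges.

We need the joint cumulant of $r$ products of kernels. By the Leonov--Shiryaev formula \cite{LS}, it equals
\[
\sum_\pi\prod_{B\in\pi}\kappa(\hbox{kernels in }B),
\]
where $\pi$ runs over the partitions of the set of vertices that connect the $r$ trees. Fix such a partition, and merge the vertices of each block. We obtain a connected graph, possibly with loops and multiple edges. It has $|\pi|$ vertices and $v-r$ internal edges, so the number of its independent cycles is
\[
L=v-r-|\pi|+1 .
\]

Consider a block $B$ with $s$ legs in total. Its kernels carry the factor $\mu^{-d(s-|B|)}$. Let $C_B$ be their joint cumulant, each kernel $U$ of degree $p$ being divided by $R^{dp/2}$. By Lemma \ref{lem:cum},
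\[
\mu^{-d(s-|B|)}C_B(x/\mu)=\mu^{d(|B|-1)}\int_{\xi_1+\dots+\xi_s=0}\widehat C_B(\mu\xi)\,e^{\ii\xi\cdot x}\,d\xi,
\]
where $\widehat C_B$ is a Schwartz function on this subspace, with uniformly bounded seminorms. The product of the prefactors over all blocks is
\[
\mu^{d(v-|\pi|)}=\mu^{d(r-1)}\mu^{dL}.
\]

We now integrate over the positions of all legs. By Fourier inversion, each internal edge and each external leg receives a momentum in $\R^d$, and momentum is conserved at each block. Since the graph is connected, the only constraint on the external momenta is that their sum be zero. We parametrize them by $\zeta\in(\R^d)^{L'}$. Choose a spanning tree of the graph, and let $\xi\in(\R^d)^L$ be the momenta of the other internal edges. Then the momentum of any internal edge $e$ has the form $A_e\xi+A_e'\zeta$, with maps as in Section \ref{s_int}.

The contribution of $\pi$ is therefore $R^{dP/2}\mu^{d(r-1)}I(\mu)$, with $I$ as in \eqref{eq:I} and the following ingredients.
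\begin{itemize}
\item Each $s_e$ is a component of some $S_{z_s}$.
\item The function $g$ is the product of the functions $g$ of the external legs. It decays faster than any power, uniformly in $z\in\Gamma^P$.
\item The function $\Phi$ is, up to a constant, the product of all the $\widehat C_B$ and all the factors $H$ and $H_0$. It is a Schwartz function, because every momentum appears in a factor $H$ or $H_0$.
\end{itemize}
Only $g$ depends on the data. Only $\Phi$ depends on $R$, on the densities, and on the law of $a$ other than through $\aeff$.

The function $\Phi$ is a polynomial in $\mu$. It is analytic in $\lambda_1,\dots,\lambda_P$, and its Schwartz seminorms are bounded uniformly for $R\ge1$ and $|\lambda_s|<c_0$. We substitute $\lambda_s=\mu^2z_s$ and use Taylor's formula with Cauchy's estimates. This gives a finite sum
\[
\Phi=\sum_{i,\gamma}\mu^iz^\gamma\,\Phi^R_{i,\gamma}+O\big((\mu^2|z|)^N\big)\quad\hbox{in }\cS,
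\]
where the functions $\Phi^R_{i,\gamma}$ are independent of $\mu$ and $z$, and bounded in $\cS$ uniformly in $R$. The remainder contributes $O(\mu^{2N}|z|^N)$ to $I$. To the other terms we apply Proposition \ref{prop:int}.

By \eqref{eq:Snorm}, the resulting coefficients and remainders grow at most polynomially in $z$. We integrate them against the exponentials in \eqref{eq:tree}. In the coefficients we replace $\Gamma_\mu$ by $\Gamma$, with an error smaller than every power of $\mu$. This proves the expansion.

Finally, write each $\delta_{j,l}$ in a fixed basis of $\cD$. Its coordinates depend on $z$ and the data. Their integrals over $\Gamma^P$ against $z^\gamma$ and the exponentials form a finite family of functionals of the data. We let $\mathbb U$ be the span of these functionals over all trees and partitions.
\end{proof}

The number $n$ affects the constant in the remainder, but not the power of $R$. This is what allows us to choose $\eta$ first and $n$ afterwards.

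\subsection{Removal of the intermediate scale}

\begin{proof}[Proof of Theorem \ref{thm:main}, {\rm(i)} and {\rm(ii)}]
Fix $N\ge1$, and put
\[
N_1=N+dr+dP,\qquad\eta=\frac1{4N_1},\qquad k(\eps)=\eps^{-d(r-1)}\kappa(Y_1^\eps,\dots,Y_r^\eps).
\]
Choose $n$ as in Proposition \ref{prop:approx}, for all $r$ observables. Let $\cV$ be the span of the functions $\eps^j\log^l\eps$ with $0\le j<N$ and $0\le l\le j/d$. This space is invariant under dilations of $\eps$.

For large $i$ set $\eps_i=2^{-i}$ and $R_i=\eps_i^{-\eta}$. For $\eps\in[\eps_i/4,\eps_i]$, Proposition \ref{prop:approx} applies with $R=R_i$. In view of \eqref{eq:crude}, replacing the observables by their approximations changes $k(\eps)$ by $O(\eps^N)$. Proposition \ref{prop:fixedR} then provides $f_i\in\cV$ such that
\begin{equation}\label{eq:window}
|k(\eps)-f_i(\eps)|\le CR_i^{N_1}\eps^{N-1/2}\le C\eps_i^{N-3/4},\qquad\eps\in[\eps_i/4,\eps_i].
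\end{equation}
In particular, $|f_{i+1}-f_i|\le C\eps_i^{N-3/4}$ on $[\eps_i/4,\eps_i/2]$.

We express $f_{i+1}-f_i$ in the basis $(\eps/\eps_i)^j\log^l(\eps/\eps_i)$. Since all norms on $\cV$ are equivalent, its coordinates are $O(\eps_i^{N-3/4})$. Hence the coefficient of $\eps^j\log^l\eps$ in $f_{i+1}-f_i$ is
\[
O\big(i^N\eps_i^{N-3/4-j}\big).
\]
This is summable in $i$, because $j\le N-1$. So $f_i$ converges to some $f\in\cV$. Summing the tails, we get $|f-f_i|\le Ci^{2N}\eps_i^{N-3/4}$ on $[\eps_i/4,\eps_i]$. Together with \eqref{eq:window}, this gives
\[
k(\eps)=f(\eps)+o(\eps^{N-1}).
\]
Such an expansion is unique, and $N$ is arbitrary. This proves (i).

As functions of the data, the coefficients of each $f_i$ belong to $\mathbb U$. A finite-dimensional space of functions is closed under pointwise convergence, so the coefficients of $f$ belong to $\mathbb U$ as well. Taking $N=j+1$ and a basis $(\cU_i)$ of $\mathbb U$, we obtain (ii).
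\end{proof}

\section{Expansion of the law}\label{s_law}

Expansions of the cumulants of each fixed order do not by themselves give an expansion of the law. We also need a bound that is explicit in the order.

\subsection{Cumulants of high order}

\begin{lemma}\label{lem:high}
Let $N_2\ge1$. For all small $\eps$ and every unit vector $\theta\in\R^r$ there is a bounded, real, centred random variable $\widetilde X$ such that
\begin{align*}
\|\widetilde X-\theta\cdot X^\eps\|_{L^m(\Omega)}&\le C_m\eps^{N_2}&&\hbox{for all }m<\infty,\\
|\kappa_m(\widetilde X)|&\le(m^2\eps^{1/4})^m&&\hbox{for all }m\ge3 .
\end{align*}
\end{lemma}

\begin{proof}
Let $p=\max p_i$, $\eta=1/(24d(p+1))$, $R=\eps^{-\eta}$ and $\ell=\log^2\eps$. Apply Proposition \ref{prop:approx} with $N_1=N_2+d$. By \eqref{eq:tree}, the sum $\sum_i\theta_iY_i^{\eps,R}$ is an integral over configurations $\alpha$. A configuration consists of an index $i$, a tree, the parameters $z_s$ and the positions of all legs.

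The integrand is bounded by $CR^{dp/2}\prod_s|e^{z_st_i}|$ times the product of the following deterministic factors:
\begin{itemize}
\item $\mu^{-ds}e^{-c\diam x/\mu}$ for a vertex with legs $x=(x_0,\dots,x_s)$;
\item $k_\mu$ for an internal edge;
\item $\langle x\rangle^{-d-1}$ for the leg carrying the test function, and $\langle x\rangle^{-d}$ for the other external legs.
\end{itemize}
Here $c$ is half the constant in \eqref{eq:K1}. Let $\rho$ be the positive measure on configurations with this majorant as its density, and let $A=CR^{dp/2}|\log\mu|^{np}$.

Fix a vertex, and integrate from the external legs towards it, using \eqref{eq:conv} at each step. This shows that the base point of the vertex has a marginal density at most $A$ under $\rho$. For the vertex $U$ the density is at most $A\langle x\rangle^{-d-1}$. After increasing $C$, the total mass of $\rho$ is therefore at most $A$.

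We truncate every kernel at range $\ell$. By the geometric mean of \eqref{eq:K1} and \eqref{eq:K2}, this changes the integral by $O(Ae^{-c\ell})$, which is smaller than every power of $\eps$. Taking the real part, we obtain a random variable
\[
\widetilde Y=\int Z_\alpha\,\rho(d\alpha),\qquad|Z_\alpha|\le1 .
\]
Each $Z_\alpha$ depends on $a(\cdot/\eps)$ only within distance $\mu\ell$ of the base points of $\alpha$, and there are at most $np+1$ such points. The variable $\widetilde X=\eps^{-d/2}(\widetilde Y-\mE\widetilde Y)$ satisfies the first estimate of the lemma.

Call two configurations adjacent if they have base points at distance at most $4\mu\ell$. The configurations adjacent to a given one have measure at most $A'\eps^d$, where $A'=CA(R\ell)^d$. By (a3), $\kappa(Z_{\alpha_1},\dots,Z_{\alpha_m})$ vanishes unless the adjacency graph on $\alpha_1,\dots,\alpha_m$ is connected. In any case the formula for cumulants in terms of moments bounds it by $m^m$. A connected graph contains one of the $m^{m-2}$ trees on $m$ labelled points. Hence
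\[
|\kappa_m(\widetilde Y)|\le m^{2m}A\,(A'\eps^d)^{m-1}.
\]
By the choice of $\eta$ we have $A,A'\le\eps^{-1/12}$ for small $\eps$. It follows that
\[
|\kappa_m(\widetilde X)|\le m^{2m}\eps^{d(m/2-1)-m/12}.
\]
For $m\ge3$ and $d\ge2$ we have $d(m/2-1)\ge m/3$, which gives the second estimate.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}, {\rm(iii)}]
Fix $N$, and let $m_0=20(N+1)$ and $\varrho=\eps^{-1/40}$. Let $M$ be an even integer in $[\varrho^3,\varrho^3+2]$. Take $\widetilde X$ from Lemma \ref{lem:high}, with $N_2$ large, and define
\[
G(w)=\sum_{m=2}^M\kappa_m(\widetilde X)\frac{w^m}{m!}.
\]
By (i), the variance of $\widetilde X$ is bounded. For $|w|\le\varrho$, $3\le m\le M$ and small $\eps$, the lemma gives
\begin{equation}\label{eq:terms}
|\kappa_m(\widetilde X)w^m|\le(M^2\varrho\,\eps^{1/4})^m\le\eps^{m/20}.
\end{equation}
Thus $|G|\le C\varrho^2$ on this disc. By Cauchy's estimate, the Taylor coefficient of order $m$ of $e^G$ is at most $e^{C\varrho^2}\varrho^{-m}$ in modulus. For $m\le M$ this coefficient equals $\mE\widetilde X^m/m!$.

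Let $s$ be real with $|s|\le\varrho/2$. The functions $\mE e^{\ii s\widetilde X}$ and $e^{G(\ii s)}$ have the same Taylor polynomial of degree $M-1$. For the first one the Taylor remainder is at most $s^M\mE\widetilde X^M/M!$. Therefore
\[
\big|\mE e^{\ii s\widetilde X}-e^{G(\ii s)}\big|\le3e^{C\varrho^2}2^{-M},
\]
which is smaller than every power of $\eps$.

By \eqref{eq:terms}, the real part of $G(\ii s)$ is bounded above, and the terms with $m>m_0$ can be dropped at a cost $O(\eps^{N+1})$. If $N_2$ is large enough, we can then replace $\widetilde X$ by $\theta\cdot X^\eps$ on both sides at the same cost. We have shown that
\[
\mE e^{\ii\tau\cdot X^\eps}=\exp\Big(\sum_{m=2}^{m_0}\frac{\ii^m}{m!}\kappa_m(\tau\cdot X^\eps)\Big)+O(\eps^{N+1}),\qquad\tau\in\R^r,\ |\tau|\le\varrho/2 .
\]

By (i), the covariance of $X^\eps$ converges to a matrix $\Lambda$. Let $X^0$ be a centred Gaussian vector with this covariance. The exponent above equals $-\frac12\tau\cdot\Lambda\tau+E_\eps(\tau)$, where $E_\eps$ is a polynomial vanishing at $\tau=0$. Again by (i), its coefficients have expansions in $\eps^{j/2}\log^l\eps$ with $j\ge2$ and $l\le j/(2d)$. Moreover, $|E_\eps(\tau)|\le C\eps\langle\tau\rangle^3\le C$ for $|\tau|\le\varrho/2$. Expanding $e^{E_\eps}$, we obtain on this ball
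\begin{multline*}
\mE e^{\ii\tau\cdot X^\eps}=e^{-\tau\cdot\Lambda\tau/2}\Big(1+\sum_{j=1}^{2N}\ \sum_{l\le j/(2d)}\eps^{j/2}\log^l\eps\;P_{j,l}(\ii\tau)\Big)\\
+O\big(\eps^{N+1/4}\langle\tau\rangle^{C}\big).
\end{multline*}
The polynomials $P_{j,l}$ are real, vanish at the origin and do not depend on $N$. It remains to integrate against $(2\pi)^{-r}\widehat\Psi(\tau)$. Since $\widehat\Psi\in\cS$, the region $|\tau|>\varrho/2$ contributes less than every power of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, {\rm(iv)}]
This is the Cornish--Fisher inversion. Suppose that $V_{i,l}$ have been chosen for $i<j$, in such a way that the expansions of the two expectations agree below the order $\eps^{j/2}$. By (iii) and Taylor's formula, their difference at the order $\eps^{j/2}$ is a finite sum of terms
\[
\eps^{j/2}\log^l\eps\;\mE\big[h(X^0)\,\partial^\gamma\Psi(X^0)\big],\qquad l\le j/(2d),\quad|\gamma|\ge1,
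\]
with polynomials $h$ that do not depend on $\Psi$. Since $\Lambda$ is invertible, we can integrate by parts $|\gamma|-1$ times against the Gaussian density. The terms with a given $l$ then add up to $\eps^{j/2}\log^l\eps\;\mE[V_{j,l}(X^0)\cdot\nabla\Psi(X^0)]$, for a polynomial map $V_{j,l}$. Adding $\eps^{j/2}\log^l\eps\,V_{j,l}(X^0)$ to the argument of $\Psi$ cancels this difference and leaves the lower orders unchanged.
\end{proof}

\section{The elliptic problem}\label{s_ell}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
We take $z=\lambda=0$, omit the contour integrals, and keep only the gradient components of $Dv$. The correction $\cE v-v$ depends only on $\nabla v$, so Lemma \ref{lem:identity} holds whenever $\nabla v\in L^2$. The recursion \eqref{eq:vi} now starts from $v_0=(-\Aeff)^{-1}\dv(H_0^\mu f)$. All error terms in the equation are in divergence form, and \eqref{eq:energy} is replaced by
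\[
\|\nabla(-\cA^\eps)^{-1}\dv h\|_{L^2}\le\nu^{-1}\|h\|_{L^2}.
\]

The symbol $S_z$ becomes $S_0(\xi)=-\xi\otimes\xi/q(\xi)$, with $S_0(0)=0$. Its components belong to $\cP_0$, so they are admissible and satisfy $|\partial^\gamma S_0|\le C_\gamma|\xi|^{-|\gamma|}$. The dyadic argument after \eqref{eq:prop} gives the kernel bound $Ck_\mu$, and also $|\nabla v_0|\le C\langle x\rangle^{-d}$. The external legs carry $\widehat\varphi_i$ or components of $S_0\widehat f$, which are bounded and rapidly decreasing. These are the properties used in Sections \ref{s_exp}--\ref{s_law}.

The one step that needs a further argument is the Fourier inversion in Proposition \ref{prop:fixedR}, because the kernels are no longer Schwartz functions. We multiply $S_0$ by $1-\psi(\xi/\delta)$ and let $\delta\to0$. The kernels converge pointwise and the bounds above are uniform in $\delta$. Hence both the position integrals and the momentum integrals converge, by dominated convergence.
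\end{proof}

\end{document}
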